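\documentclass{amsart}
\usepackage{amssymb}
\usepackage[unicode]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fW}{\mathfrak W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\bT}{\mathbb T}
\newcommand{\bL}{\mathbb L}
\newcommand{\bW}{\mathbb W}
\newcommand{\CC}{\mathbb C}
\newcommand{\bK}{\mathbf K}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}
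\newcommand{\Aff}{\mathbf{Aff}}
\newcommand{\Curv}{\mathbf{Curv}}
\newcommand{\Br}{\mathbf{Br}}
\newcommand{\PrL}{\mathbf{Pr}}
\newcommand{\Corr}{\mathbf{Corr}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\nb}{\mathrm{nb}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\title{A categorical Gromov--Witten theory in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Gromov--Witten theory of a smooth projective variety $X$ is, in all genera and at the level of derived categories, an algebra over the modular operad of stable curves.
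The derived stacks of stable maps form a Segal modular operad, and this extends to all genera the lax action on $\QCoh(X)$ that Mann and Robalo found in genus zero.
We then remove the laxness.
Chains of rational curves in $X$ are the morphisms of a category, whose representations form a self-dual category $\cQ_X$.
The Gromov--Witten kernels lift to $\cQ_X$, where they satisfy the gluing axioms up to coherent equivalence.
The pairing on $\cQ_X$ categorifies the metric of Givental and Lee, and the field theory categorifies quantum $K$-theory.
\end{abstract}

\maketitle

A cohomological field theory, in the sense of Kontsevich and Manin \cite{KM}, is an algebra over the homology of the modular operad $\Mbar$ of stable curves \cite{GK}.
It consists of a vector space with a nondegenerate symmetric pairing, together with tensors over the stacks $\Mbar_{g,n}$ whose restrictions to the boundary divisors are computed by contraction.
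The basic example is the Gromov--Witten theory of a smooth projective variety $X$.
A program going back to Manin and To\"en asks for the same structure with derived categories in place of cohomology.

Mann and Robalo \cite{MR} carried this out in genus zero, building on To\"en's brane actions \cite{Toen}.
They showed that $\QCoh(X)$ is a \emph{lax} algebra over the operad of stable rational curves, and raised the question of higher genus \cite[Remark 1.2.1]{MR}.
That question is the first motivation given by Hackney, Robertson and Yau for their theory of higher modular operads \cite{HRY}.
Our first theorem answers it.

\begin{thmx}\label{thmA}
The derived stacks of stable maps to $X$, in all genera, form a graphical presheaf satisfying the Segal condition, with $X$ as its object of colors.
They make $\QCoh(X)$ into a lax cohomological field theory.
\end{thmx}

A lax theory has comparison maps where one would like to have equivalences.
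The reason is geometric.
If the stabilization of a curve in $X$ has a node, then the curve itself may have a chain of rational components in place of that node, and it can be cut open at any node of the chain.
In $K$-theory, Givental \cite{Giv} and Lee \cite{Lee} correct for this by inclusion--exclusion, which deforms the metric.
The main goal of this paper is to make the correction at the level of categories.
We do so by deforming the category.

For a curve class $\beta$, let $Z_{g,n,\beta}$ be the derived stack of stable maps, with the convention that $Z_{0,2,0}=X$.
It has evaluation maps $\ev_i$ to $X$ and, when $2g-2+n>0$, a stabilization map $\st$ to $\Mbar_{g,n}$.
We write $f_\sharp$ for the left adjoint of $f^*$.

\begin{thmx}\label{thmB}
Concatenation of rational curves makes
\[
T=\bigoplus_{\beta}(\ev_2)_\sharp\,\ev_1^*\qquad(\ev_1,\ev_2\colon Z_{0,2,\beta}\to X)
\]
into a monad on $\QCoh(X)$.
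Its category of modules $\cQ_X$ is compactly generated and has a perfect symmetric pairing $b$.
There is a cohomological field theory
\[
V_{g,n}\in \cQ_X^{\otimes n}\otimes\QCoh(\Mbar_{g,n}),\qquad 2g-2+n>0,
\]
in which the gluing maps are equivalences, coherent to all orders.
The object of $\QCoh(X^n\times\Mbar_{g,n})$ underlying $V_{g,n}$ is the sum of the duals of the Gromov--Witten kernels,
\[
\bigoplus_\beta\bigl((\ev,\st)_*\cO_{Z_{g,n,\beta}}\bigr)^\vee .
\]
\end{thmx}

The precise meaning of `field theory' is given in Definition~\ref{def:cohft}.
If $X$ contains no rational curves then $\cQ_X=\QCoh(X)$.
For projective space, $\cQ_X$ is the derived category of Beilinson's quiver with one loop added (Example~\ref{ex:proj}).
In general we recover quantum $K$-theory by pairing with the free modules $\Fr(E)$.

\begin{thmx}\label{thmC}
Let $E_1,E_2,\dots$ be perfect complexes on $X$. Then
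\begin{align*}
b(\Fr E_1^\vee,\Fr E_2^\vee)&\simeq\bigoplus_\beta R\Gamma(Z_{0,2,\beta},\ev_1^*E_1\otimes\ev_2^*E_2)^\vee,\\
b^{\otimes n}(\Fr E_1^\vee\otimes\dots\otimes\Fr E_n^\vee,\,V_{g,n})&\simeq\bigoplus_\beta\bigl(\st_*(\ev_1^*E_1\otimes\dots\otimes\ev_n^*E_n)\bigr)^\vee .
\end{align*}
Moreover $\Fr(\cO_X)$ is a unit: contracting it with $V_{g,n+1}$ gives the pullback of $V_{g,n}$ along $\Mbar_{g,n+1}\to\Mbar_{g,n}$.
\end{thmx}

The structure sheaf of $Z_{g,n,\beta}$ represents Lee's virtual structure sheaf (see \cite{MR,PY}).
So the Euler characteristics of the summands in the first line are the coefficients of the Givental--Lee metric.
The summands in the second line are dual to complexes representing the quantum $K$-classes.

The idea of the proof is to regard two-pointed rational curves in $X$ as the morphisms of a category $\bX$ whose objects are the points of $X$.
This category acts on the stacks of stable maps by attaching curves at the marked points, and $\cQ_X$ is its category of representations.
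Reversing a curve identifies $\bX$ with its opposite, so two representations can be paired by a coend.
The bar construction which computes the coend turns out to be the \v Cech complex of the normal crossings divisor lying over a node.
To keep track of coherence, we express every stack involved as a value of the single graphical presheaf of Theorem~\ref{thmA}.

\subsection*{Further directions and related work}
The local geometry that we use in Proposition~\ref{prop:descent} is classical.
It underlies the splitting axioms in \cite{Beh,Giv,Lee}, and versions for derived stacks appear in genus zero in \cite{MR} and in all genera in the work of Porta and Yu \cite{PY}.
The stacks of curves with degrees are due to Costello \cite{Cos}.
To our knowledge, the category $\cQ_X$, its duality, and the coherent theory are new, and Theorem~\ref{thmB} is new even in genus zero.

The category $\bX$ is an algebraic relative of the flow categories of Cohen, Jones and Segal \cite{CJS}; see also \cite{LT}.
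Gluing by coends is familiar from modular functors \cite{MW}, and the use of Brauer diagrams to encode modular operads can be found in \cite{Stoll}.

We do not treat orbifold targets, and we construct the unit equivalences of Theorem~\ref{thmC} without proving higher coherences for them.
The other motivation in \cite{HRY}, which concerns the Grothendieck--Teichm\"uller group, is pursued in \cite{BR} and plays no role here.

\section{Graphs, stable maps, and field theories}\label{sec:graphs}

We work over $\CC$. Categories are $\infty$-categories and fiber products of stacks are derived.
Let $\Aff$ be the category of connected derived affine schemes that are almost of finite type.
A \emph{prestack} is a presheaf of spaces on $\Aff$.
Since test schemes are connected, a disjoint union of stacks is also their coproduct as prestacks.
We write $\PrL$ for the category of presentable stable $\CC$-linear categories and colimit-preserving functors, with its usual tensor product and unit $\Vect$.

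Fix a smooth projective variety $X$, and let $A\subseteq H_2(X,\mathbb Z)$ be the monoid generated by the classes of algebraic curves.
Only $0$ is invertible in $A$, and each element can be written as a sum of nonzero elements in finitely many ways.

\subsection{The presheaf of stable maps}

We use the graphs of \cite[\S1]{HRY}.
They may have loose ends, called legs, and they include the exceptional edge, which has no vertices.
A graphical map $H\to G$ sends arcs to arcs and sends each vertex of $H$ to a connected graph embedded in $G$.
These embedded graphs have disjoint sets of vertices, and an embedding is allowed to cut edges open.
A map is \emph{active} if it is a bijection on legs.

\begin{definition}
An \emph{$A$-graph} is a graph in which each vertex $v$ has a genus $g_v\in\mathbb N$ and a degree $\beta_v\in A$, such that $\beta_v\neq0$ or $2g_v-2+|\nb(v)|>0$.
Let $\bU_A$ be the category of connected $A$-graphs and of graphical maps under which each vertex has the total genus and the total degree of its image.
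\end{definition}

Total genus includes the first Betti number.
For $A=0$ this is the stable graphical category of \cite[\S4.2]{HRY}.
We also allow finite disjoint unions of graphs.
A map out of a disjoint union is a map out of each component, and presheaves are extended to disjoint unions by taking products.
For a stable graph $\Gamma$ we put $\Mbar_\Gamma=\prod_v\Mbar_{g_v,\nb(v)}$.

Let $\fM_{g,n,\beta}$ be Costello's stack \cite[\S2]{Cos} of prestable curves whose irreducible components carry degrees in $A$ with sum $\beta$, such that components of degree zero are stable.
It is \'etale over the stack of prestable curves, hence smooth.

\begin{construction}\label{con:Z}
For an $A$-graph $G$, put $\fM_G=\prod_v\fM_{g_v,\nb(v),\beta_v}$.
Let $\cC_G\to\fM_G$ be obtained by gluing the universal curves along the internal edges of $G$.
An exceptional edge contributes a point to $\cC_G$.

A map $H\to G$ gives a morphism $\fM_G\to\fM_H$, by gluing the curves in the image of each vertex of $H$.
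It also gives a morphism
\begin{equation}\label{eq:curves}
\cC_H\times_{\fM_H}\fM_G\longrightarrow\cC_G .
\end{equation}
These are compatible with composition, by the universal property of gluing.

Let $Z(G)$ be the prestack whose $S$-points consist of a map $S\to\fM_G$ and a map $\cC_G\times_{\fM_G}S\to X$ which has the prescribed degree on each irreducible component of each geometric fiber.
Restriction along \eqref{eq:curves} makes $Z$ a presheaf on $\bU_A$, with a map to the presheaf $\fM$.
\end{construction}

The value of $Z$ on the exceptional edge is $X$.
Its value on a star is the derived stack of stable maps $Z_{g,n,\beta}$ of \cite{STV,MR}.

\begin{proposition}\label{prop:segal}
The presheaf $Z$ has the following properties.
\begin{enumerate}
\item (Segal condition.) Suppose that each component of $G$ has a vertex, and let $E$ be the set of internal edges. Then
\[
Z(G)\simeq\Bigl(\prod_vZ_{g_v,\nb(v),\beta_v}\Bigr)\times_{(X\times X)^{E}}X^E .
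\]
\item If $H\to G$ is a disjoint union of active maps, then $Z(G)\simeq Z(H)\times_{\fM_H}\fM_G$.
\item Each $Z(G)$ is a proper, quasi-smooth derived Deligne--Mumford stack.
\end{enumerate}
\end{proposition}

\begin{proof}
The curve $\cC_G$ is the pushout of the closed immersion of two sections for each edge along the map which identifies them.
All of these schemes are flat over $\fM_G$, so the square is a pushout of derived schemes after any base change.
Mapping to $X$ gives (1).
In the situation of (2), the map \eqref{eq:curves} is an isomorphism.
Statement (3) is known for stars \cite{STV}, and follows in general from (1) because $X$ is smooth and projective.
\end{proof}

This proves the first sentence of Theorem~\ref{thmA}.
Note that, by (3), any map from $Z(G)$ to a smooth separated Deligne--Mumford stack is proper and quasi-smooth.

\subsection{Field theories with values in categories}

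It is convenient to allow disconnected curves, so that the two kinds of gluing can be treated together.

\begin{definition}
Let $\Br$ be the category whose objects are finite sets, and in which a morphism $I\to I'$ is an injection $I'\to I$ together with a partition of $I\setminus I'$ into pairs.
It is symmetric monoidal under disjoint union.

A \emph{category with pairing} is a symmetric monoidal functor $\Br\to\PrL$, written $I\mapsto\cQ^{\otimes I}$.
Its value on $\{1,2\}\to\varnothing$ is a symmetric pairing $b\colon\cQ\otimes\cQ\to\Vect$.
We call $b$ \emph{perfect} if it exhibits $\cQ$ as its own dual.
\end{definition}

\begin{definition}
Let $\Curv$ be the following category.
An object $(B,I,C)$ consists of a connected affine scheme $B$ of finite type and a finite disjoint union $C$ of stable curves over $B$, whose marked points are indexed by $I$.
A morphism $(B,I,C)\to(B',I',C')$ consists of a map $B'\to B$, a morphism $I\to I'$ in $\Br$, and an isomorphism between $C'$ and the curve obtained from $C\times_BB'$ by gluing the given pairs.
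Products of bases and disjoint unions of curves make $\Curv$ symmetric monoidal.
\end{definition}

\begin{definition}\label{def:cohft}
Let $\cQ$ be a category with a perfect pairing.
The symmetric monoidal functor
\[
\Curv\to\PrL,\qquad(B,I,C)\mapsto\cQ^{\otimes I}\otimes\QCoh(B)
\]
classifies a symmetric monoidal cocartesian fibration over $\Curv$.
A \emph{lax cohomological field theory} on $\cQ$ is a symmetric monoidal section $V$ of this fibration which sends base changes to cocartesian morphisms.
It is a \emph{cohomological field theory} if it sends every morphism to a cocartesian morphism.
\end{definition}

Compatibility with base change says that $V$ is given by $\Sigma_n$-equivariant objects $V_{g,n}\in\cQ^{\otimes n}\otimes\QCoh(\Mbar_{g,n})$.
For the two kinds of boundary maps $\xi$, the section provides morphisms
\[
b(V_{g,n+1}\boxtimes V_{g',n'+1})\to\xi^*V_{g+g',n+n'},\qquad b(V_{g,n+2})\to\xi^*V_{g+1,n},
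\]
together with all of the homotopies relating iterated gluings.
The theory is a genuine one exactly when these morphisms are equivalences.

\section{Representations of category prestacks}\label{sec:rep}

This section contains the formal part of the argument.
We define representations of a category internal to prestacks, and we show that they can be pushed forward along suitable fibrations.

\subsection{Pushforward}

Let $\bK$ be the category of functors from $\Aff^{\op}$ to small categories.
We call its objects \emph{category prestacks}.
Taking nerves identifies them with complete Segal objects $\bY_\bullet$ in prestacks.

\begin{definition}
For $\bY\in\bK$, let $\Rep(\bY)$ be the category of natural transformations $\bY\to\QCoh$.
\end{definition}

Thus $\Rep(S\times[n])=\Fun([n],\QCoh(S))$, and $\Rep$ takes colimits in $\bK$ to limits.
It has values in commutative algebras in $\PrL$, with colimits and tensor products computed objectwise.
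A morphism of representations is an equivalence if it is one at every object $S\to\bY$, where $S\in\Aff$.

\begin{lemma}\label{lem:cofinal}
Let $g\colon\bY\to S$ be a map to a prestack, and suppose that $u\colon\bW\to\bY$ is cofinal on each test scheme.
Then for $F\in\Rep(\bY)$ and $G\in\QCoh(S)$, the map
\[
\Map(F,g^*G)\to\Map(u^*F,u^*g^*G)
\]
is an equivalence.
\end{lemma}

\begin{proof}
The category $\Rep(\bY)$ is the limit, over arrows $R'\to R$ in $\Aff$, of the categories $\Fun(\bY(R),\QCoh(R'))$.
In each of these, the mapping space in question is the limit over $s\in S(R)$ of $\Map(\colim_{\bY(R)_s}F,G_s)$.
Since $S(R)$ is a groupoid, $u$ is cofinal on each fiber, and so these colimits are unchanged.
\end{proof}

\begin{definition}
A morphism $g$ in $\bK$ is \emph{admissible} if, for every base change $g'$ of $g$, the functor $g'^*$ has a left adjoint $g'_\sharp$ which commutes with further base change and satisfies the projection formula $g'_\sharp(F\otimes g'^*G)\simeq g'_\sharp F\otimes G$.
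\end{definition}

Admissible maps are closed under base change and composition.
They are therefore closed under products, and
\begin{equation}\label{eq:kunneth}
(g_1\times g_2)_\sharp(F_1\boxtimes F_2)\simeq g_{1\sharp}F_1\boxtimes g_{2\sharp}F_2 .
\end{equation}

By a \emph{cocartesian fibration} in $\bK$ we mean a map which is one on each test scheme, and for which restriction of test schemes preserves cocartesian morphisms.
Left fibrations and projections are examples.

\begin{proposition}\label{prop:admissible}
Let $g\colon\bY\to\bY'$ be a cocartesian fibration in $\bK$.
Suppose that, for each $S\to\bY'$ with $S\in\Aff$, every term $g_n\colon Y_n\to S$ of the nerve of the fiber is a disjoint union of derived Deligne--Mumford stacks which are proper and quasi-smooth over $S$.
Then $g$ is admissible, and
\begin{equation}\label{eq:bar}
(g_\sharp F)|_S\simeq\colim_{[n]\in\Delta^{\op}}(g_n)_\sharp F_n ,
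\end{equation}
where $F_n$ is the restriction of $F$ along the first vertex map.
\end{proposition}

\begin{proof}
We proceed through four increasingly general cases.

First let $g\colon Y\to S$ be a proper, quasi-smooth derived Deligne--Mumford stack over $S\in\Aff$.
Since we are in characteristic zero, $\QCoh(Y)$ is compactly generated by the perfect complexes, and $g_*$ commutes with base change and preserves perfect complexes (see \cite{HR} and, for derived stacks, \cite{Khan}).
For perfect $F$, the object $(g_*F^\vee)^\vee$ corepresents $G\mapsto\Map(F,g^*G)$.
Extending by colimits gives $g_\sharp$, and it commutes with base change because $g_*$ does.
For a disjoint union of such stacks we take the direct sum.

Next let $\bY'=S\times J$ for a small category $J$, and suppose that the required left adjoints exist for the fibers $\bY_j\to S$.
By \cite{GHN}, $\Rep(\bY)$ is the category of sections of the cartesian fibration over $J$ classified by $j\mapsto\Rep(\bY_j)$.
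The functor $g^*$ is induced by a map of cartesian fibrations over $J$ which preserves cartesian morphisms and has a left adjoint on each fiber.
By \cite[7.3.2.6]{HA} it has a left adjoint, which is computed fiber by fiber.

Now let $\bY'=S$.
Write $\bW\to\Delta^{\op}$ for the left fibration classified by the nerve $Y_\bullet$.
The first vertex map $\bW\to\bY$ is cofinal on each test scheme; this is the Bousfield--Kan formula \cite{MG}.
Lemma~\ref{lem:cofinal} and the two previous cases show that $g_\sharp$ exists and is given by \eqref{eq:bar}.
In particular it commutes with base change in $S$.

Finally, any $\bY'$ is a colimit of objects $S\times[n]$.
Pullback along a cocartesian fibration preserves colimits, so $g^*$ is the limit of the corresponding functors over the objects $S\times[n]$.
We have shown that these have left adjoints which commute with base change.
Hence so does $g^*$, by \cite[4.7.4.18]{HA}.
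The projection formula can be checked over $S\in\Aff$, where it holds because $\QCoh(S)$ is generated by its unit under colimits and shifts.
The hypotheses are stable under base change, so $g$ is admissible.
\end{proof}

\subsection{Correspondences}\label{subsec:corr}

We use the span construction of \cite{Bar,HHLN}.
Its input is a category with two classes of maps, called backward and forward, such that pullbacks of a forward map along a backward map exist and preserve both classes.
It is functorial for functors preserving the two classes and these pullbacks.
It also preserves products, and hence symmetric monoidal structures.

Let $\Span(\bK)$ be formed using all maps in both directions, and let $\Corr\subseteq\Span(\bK)$ be the subcategory of spans whose forward map is admissible.
The following is a form of Barwick's unfurling construction \cite{Bar}.

\begin{construction}
Let $\bE\to\bK$ be the cartesian fibration classified by $\Rep$.
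Its objects are pairs $(\bY,F)$, and it is symmetric monoidal under $\boxtimes$.
Form $\Span(\bE)$ using cartesian morphisms as backward maps and all morphisms as forward maps.
This gives a symmetric monoidal functor $\Span(\bE)\to\Span(\bK)$.

The space of morphisms $(\bY,F)\to(\bY',F')$ lying over a span $\bY\xleftarrow{r}\bW\xrightarrow{q}\bY'$ is $\Map(r^*F,q^*F')$.
The structure sheaves define a symmetric monoidal section $\cO\colon\Span(\bK)\to\Span(\bE)$.
\end{construction}

\begin{lemma}\label{lem:unfurl}
If $q$ is admissible, then the morphism $(\bY,F)\to(\bY',q_\sharp r^*F)$ given by the unit is cocartesian for $\Span(\bE)\to\Span(\bK)$.
Such morphisms are closed under $\boxtimes$.
Consequently $\Rep$ extends to a lax symmetric monoidal functor $\Corr\to\PrL$.
\end{lemma}

\begin{proof}
Let $\bY'\xleftarrow{r'}\bW'\xrightarrow{q'}\bY''$ be any span, and let $\bar r$ and $\bar q$ be the projections from $\bW\times_{\bY'}\bW'$ to $\bW$ and $\bW'$.
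Base change gives
\[
\Map(r'^*q_\sharp r^*F,\,q'^*F'')\simeq\Map(\bar q_\sharp\bar r^*r^*F,\,q'^*F'')\simeq\Map(\bar r^*r^*F,\,\bar q^*q'^*F''),
\]
which is the condition for being cocartesian.
Closure under $\boxtimes$ is \eqref{eq:kunneth}.
So over $\Corr$ we have a symmetric monoidal cocartesian fibration.
The functor which classifies it lifts to $\PrL$, since all of the operations preserve colimits in each variable and $\Rep(\operatorname{Spec}\CC)=\Vect$.
\end{proof}

\section{The category \texorpdfstring{$\cQ_X$}{QX}}\label{sec:Q}

We now construct the category of Theorem~\ref{thmB} and its pairing.
Only curves of genus zero with two marked points are involved.

\subsection{Chains of rational curves}

For $\gamma_1,\dots,\gamma_n\in A$, let $L(\gamma_1,\dots,\gamma_n)$ be the linear $A$-graph with one vertex of genus zero and degree $\gamma_i$ for each nonzero $\gamma_i$, in the given order.
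It is the exceptional edge if all of the $\gamma_i$ vanish.

\begin{construction}\label{con:X}
Define a simplicial prestack by
\[
\bX_n=\coprod_{(\gamma_1,\dots,\gamma_n)\in A^n}Z(L(\gamma_1,\dots,\gamma_n)).
\]
An inner face adds two consecutive degrees, and is induced by an active map of linear graphs.
An outer face discards the first or last degree, and is induced by an embedding.
A degeneracy inserts a zero, which does not change the graph.

By Proposition~\ref{prop:segal}(1) this is a Segal object.
It is complete, since a morphism of nonzero degree cannot be invertible.
Hence $\bX\in\bK$, and we define
\[
\cQ_X=\Rep(\bX).
\]
\end{construction}

The objects of $\bX$ are the points of $X$.
A morphism $x\to y$ other than an identity is a stable map of genus zero whose two marked points go to $x$ and $y$.
Reversal of linear graphs gives an equivalence $\bX^{\op}\simeq\bX$.
Let $\iota\colon X\to\bX$ be the inclusion of the objects.

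\begin{lemma}\label{lem:free}
The functor $\iota^*\colon\cQ_X\to\QCoh(X)$ has a left adjoint $\Fr$ and is monadic, with monad $T$ as in Theorem~\ref{thmB}.
The category $\cQ_X$ is compactly generated.
For each $\bY\in\bK$, the external product $\cQ_X\otimes\Rep(\bY)\to\Rep(\bX\times\bY)$ is an equivalence.
\end{lemma}

\begin{proof}
Let $X{\downarrow}\bX$ be the comma category, whose $n$-simplices are $\bX_{n+1}$.
It has a source map $s$ to $X$ and a target map $t$ to $\bX$.
The map $t$ is a left fibration whose fibers are those of $\ev_2\colon\coprod_\beta Z_{0,2,\beta}\to X$, so it is admissible by Proposition~\ref{prop:admissible}.
Identity morphisms give a left adjoint $j$ of $s$, whence $s^*$ is left adjoint to $j^*$.
As $\iota=tj$, the functor $\Fr=t_\sharp s^*$ is left adjoint to $\iota^*$.
Base change gives $\iota^*\Fr\simeq T$.

The functor $\iota^*$ is conservative and preserves colimits.
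So it is monadic, and $\Fr$ takes compact generators to compact generators.

In particular $\cQ_X$ is dualizable, so both sides of the last assertion take colimits in $\bY$ to limits.
For $\bY=\operatorname{Spec}R\times[n]$, both sides are the category of functors from $[n]$ to $R$-modules in $\cQ_X$.
\end{proof}

\subsection{The pairing}

\begin{construction}\label{con:T}
For a set $e=\{a,a'\}$ with two elements, put
\[
(\bT_e)_n=\coprod Z\bigl(L(\gamma_a^1,\dots,\gamma_a^n,\delta,\gamma_{a'}^n,\dots,\gamma_{a'}^1)\bigr),
\]
where the union is over all choices of the degrees.
The simplicial structure is that of the edgewise subdivision $(\bT_e)_n=\bX_{2n+1}$.
The description by graphs is symmetric in $a$ and $a'$, so it is functorial in the set $e$.

Restriction to the two subgraphs $L(\gamma_a^1,\dots,\gamma_a^n)$ and $L(\gamma_{a'}^1,\dots,\gamma_{a'}^n)$ gives a right fibration $\bT_e\to\bX^e$.
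The map from $\bT_e$ to a point is admissible by Proposition~\ref{prop:admissible}.
\end{construction}

If we order $e$, then $\bT=\bT_e$ is the twisted arrow category of $\bX$, whose $n$-simplices are strings of arrows
\[
x_0\to\dots\to x_n\to z_n\to\dots\to z_0 .
\]
Recall that the two projections from a twisted arrow category are cofinal.

\begin{construction}\label{con:L}
Let $\bP_0$ be the category of pairs $(I,m)$, where $I$ is a finite set and $m$ is a set of disjoint pairs in $I$.
We call the elements of $m$ \emph{edges}, and the elements of $I$ lying in no edge \emph{legs}.
A morphism $(I,m)\to(I',m')$ is an injection $I'\to I$ carrying $m'$ into $m$.
It is a \emph{cut} if the injection is bijective.
It is a \emph{gluing} if $I\setminus I'$ is the union of the edges in $m\setminus m'$.
With cuts as backward maps and gluings as forward maps, $\Br$ is the full subcategory of $\Span(\bP_0)$ on the objects without edges.

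Define $\bL\colon\bP_0\to\bK$ by
\[
\bL(I,m)=\prod_{\text{legs}}\bX\times\prod_{e\in m}\bT_e ,
\]
with structure maps given by projections and by the maps $\bT_e\to\bX^e$.
This functor is symmetric monoidal.
It takes gluings to admissible projections, and it preserves pullbacks of gluings along cuts.
So it induces a symmetric monoidal functor $\Br\to\Corr$.
\end{construction}

By Lemmas~\ref{lem:unfurl} and~\ref{lem:free}, the composite $\Br\to\Corr\to\PrL$ is symmetric monoidal.
It makes $\cQ_X$ into a category with pairing.
The pairing $b$ is pullback and pushforward along the span $\bX\times\bX\leftarrow\bT\to\operatorname{Spec}\CC$.

\begin{proposition}\label{prop:perfect}
The pairing $b$ is perfect.
If $p\colon X\to\operatorname{Spec}\CC$ is the projection, then
\begin{equation}\label{eq:freepairing}
b(\Fr E,G)\simeq p_\sharp(E\otimes\iota^*G),
\end{equation}
naturally in $E\in\QCoh(X)$ and $G\in\cQ_X$.
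\end{proposition}

\begin{proof}
The map $\bT^{\op}\to\bX^{\op}\times\bX^{\op}\simeq\bX\times\bX$ is a left fibration, and it is admissible by Proposition~\ref{prop:admissible}.
Let $K\in\cQ_X\otimes\cQ_X$ be the pushforward of $\cO$ along it.
Both $b$ and $K$ are symmetric, so it is enough to verify one triangle identity.

By Lemma~\ref{lem:unfurl}, the composite $(b\otimes\id)(\id\otimes K)$ is $q_\sharp r^*$ for a span $\bX\xleftarrow{r}\bW\xrightarrow{q}\bX$, where $\bW=\bT\times_{\bX}\bT^{\op}$.
An $n$-simplex of $\bW$ is a string
\[
x_0\to\dots\to x_n\to z_n\to\dots\to z_0\to y_0\to\dots\to y_n .
\]
The map $r$ records the $x_i$ and the map $q$ records the $y_i$.
The composites $x_i\to y_i$ form a natural transformation $r\to q$, and so we have a map $q_\sharp r^*F\to F$.

We check that this is an equivalence at an object $y\colon S\to\bX$.
The fiber of $q$ at $y$ is the twisted arrow category of the slice $\bX_{/y}$, and $r$ factors through its projection to $\bX_{/y}$.
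This projection is cofinal, and so is the inclusion of the terminal object $S\to\bX_{/y}$.
Two applications of Lemma~\ref{lem:cofinal} identify $(q_\sharp r^*F)|_S$ with $F|_S$, as required.

For \eqref{eq:freepairing}, recall that $\Fr=t_\sharp s^*$.
By base change and the projection formula, $b(\Fr E,G)$ is the pushforward to a point of the representation $E(x)\otimes G(z)$ of the category of strings $x\to x'\to z$.
Here $x$ ranges over the prestack $X$.
The fiber at $x$ is the twisted arrow category of $\bX_{x/}$.
Its projection to $(\bX_{x/})^{\op}$ is cofinal, and the identity of $x$ is terminal there.
By Lemma~\ref{lem:cofinal}, the pushforward to $X$ is $E\otimes\iota^*G$.
\end{proof}

\section{Construction of the field theory}\label{sec:theory}

The purpose of this section is to prove Theorems~\ref{thmA} and~\ref{thmB}.
We first construct the section $V$, which is a formal matter.
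We then show that it takes gluings to cocartesian morphisms.

\subsection{Subdivided graphs}

\begin{definition}
Let $\bP$ be the category whose objects $p=(B,I,m,C)$ consist of an object $(B,I,C)$ of $\Curv$ and a set $m$ of disjoint pairs in $I$.
A morphism $p\to p'$ consists of
\begin{itemize}
\item a map $u\colon B\to B'$,
\item a union $C_1$ of connected components of $C$, with marked points $I_1\subseteq I$,
\item an injection $I'\to I_1$ which carries $m'$ into $m$, such that $I_1\setminus I'$ is a union of pairs from $m$, and
\item an isomorphism between $u^*C'$ and the curve obtained from $C_1$ by gluing those pairs.
\end{itemize}
It is a \emph{cut} if $C_1=C$ and $I'\to I$ is bijective.
It is a \emph{gluing} if $C_1=C$, the map $u$ is invertible, and it lies over a gluing in $\bP_0$.
\end{definition}

The pullback of a gluing along a cut is obtained by changing the base and adding the extra edges.
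Taking cuts as backward maps and gluings as forward maps, $\Curv$ is the full subcategory of $\Span(\bP)$ on the objects without edges.
The category $\bP$ is symmetric monoidal, and its unit is terminal.
We extend $\bL$ to $\bP$ by setting $\bL(p)=B\times\bL(I,m)$.

An object $p$ determines a stable graph $\Gamma$, possibly disconnected.
Its vertices are the components of $C$, its half-edges are the elements of $I$, and its internal edges are the elements of $m$.
The curve $C$ gives a map $B\to\Mbar_\Gamma$.

\begin{construction}\label{con:Y}
A \emph{string} $\sigma$ of length $n$ on $p$ consists of the following elements of $A$:
\begin{itemize}
\item $\beta_v$ for each vertex $v$ of $\Gamma$,
\item $\gamma_a^1,\dots,\gamma_a^n$ for each half-edge $a\in I$, and
\item $\delta_e$ for each edge $e\in m$.
\end{itemize}
It determines an $A$-graph $G(\sigma)$.
Give the vertex $v$ degree $\beta_v$.
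Along each half-edge $a$, moving away from its vertex, insert bivalent vertices of genus zero and degrees $\gamma_a^1,\dots,\gamma_a^n$.
Insert one more, of degree $\delta_e$, in the middle of each edge $e$.
Omit any inserted vertex whose degree is zero.

Strings are functorial in two ways.
\begin{enumerate}
\item Given $\theta\colon[k]\to[n]$, add the $\gamma_a^i$ with $i\le\theta(0)$ to the degree of the vertex of $a$.
Add together those with $\theta(j-1)<i\le\theta(j)$ to form the new $\gamma_a^j$.
Add those with $i>\theta(k)$ to $\delta_e$ if $a$ lies in an edge $e$, and discard them if $a$ is a leg.
\item Given $p\to p'$, give each vertex of $\Gamma'$ the total degree of the vertices and subdivided edges that are glued to form it.
Keep $\gamma_a^i$ for $a\in I'$ and $\delta_e$ for $e\in m'$, and discard the rest.
\end{enumerate}
In both cases the new string $\sigma'$ comes with a graphical map $G(\sigma')\to G(\sigma)$, which sends each vertex to the subgraph whose degrees were added to form it.
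These operations, and these maps, are compatible with composition and with each other.

Stabilizing the curves at the vertices of $\Gamma$ gives maps $Z(G(\sigma))\to\fM_{G(\sigma)}\to\Mbar_\Gamma$.
They are natural for both operations, because the stabilization of a curve is unique up to unique isomorphism.
We obtain a functor $\bY$ from $\bP$ to simplicial prestacks,
\[
\bY(p)_n=B\times_{\Mbar_\Gamma}\coprod_{\sigma\text{ of length }n}Z(G(\sigma)).
\]
The linear graphs that subdivide the legs and edges of $\Gamma$ embed in $G(\sigma)$.
Restriction to them defines a natural transformation $\pi\colon\bY\to\bL$.
\end{construction}

\begin{lemma}\label{lem:Y}
Each $\pi_p\colon\bY(p)\to\bL(p)$ is an admissible left fibration in $\bK$.
The naturality square of $\pi$ at a cut is cartesian.
The functor $\bY$ and the transformation $\pi$ are symmetric monoidal.
\end{lemma}

\begin{proof}
The Segal condition for $Z$ gives
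\begin{equation}\label{eq:Yn}
\bY(p)_n\simeq\Bigl(\prod_v\coprod_{\beta}Z_{g_v,\nb(v),\beta}\Bigr)\times_{\Mbar_\Gamma\times X^I}\bL(p)_n .
\end{equation}
Here $\bL(p)_n\to X^I$ evaluates each chain at the end adjacent to a vertex of $\Gamma$, so it factors through the first vertex map $\bL(p)_n\to\bL(p)_0$.
Hence $\pi_p$ is a left fibration over a complete Segal object, and $\bY(p)$ lies in $\bK$.
Its fibers satisfy the hypothesis of Proposition~\ref{prop:admissible}, by Proposition~\ref{prop:segal}(3).
Neither the first factor of \eqref{eq:Yn} nor the base of the fiber product is changed by a cut, which gives the second assertion.

Since the unit of $\bP$ is terminal and $\bK$ is cartesian monoidal, every functor $\bP\to\bK$ has a unique oplax symmetric monoidal structure, and every natural transformation respects it \cite[2.4.3.9]{HA}.
The comparison maps for $\bY$ are equivalences by \eqref{eq:Yn}.
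\end{proof}

\begin{construction}\label{con:V}
The functor $\bL$ preserves pullbacks of gluings along cuts.
By Lemma~\ref{lem:Y}, so does $\bY$.
Give $[1]$ the structure in which its arrow is forward, and apply $\Span$ to $\pi\colon\bP\times[1]\to\bK$.
Restricting to $\Curv$, we obtain symmetric monoidal functors
\[
\bY,\bL\colon\Curv\to\Span(\bK)
\]
and a monoidal transformation $\pi\colon\bY\to\bL$ whose components are admissible forward maps.
The functor $\bL$ lands in $\Corr$, and by Lemma~\ref{lem:free} its composite with $\Rep$ is $(B,I,C)\mapsto\cQ_X^{\otimes I}\otimes\QCoh(B)$.

The section $\cO$ lifts $\bY$ to a symmetric monoidal functor $\Curv\to\Span(\bE)$.
By Lemma~\ref{lem:unfurl}, the components of $\pi$ have cocartesian lifts, and these are closed under $\boxtimes$.
Transporting along them gives a symmetric monoidal lift $V$ of $\bL$, with
\[
V(B,I,C)=\pi_\sharp\cO .
\]
It takes base changes to cocartesian morphisms, by Lemma~\ref{lem:Y}.
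So $V$ is a lax cohomological field theory on $\cQ_X$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The Segal condition is Proposition~\ref{prop:segal}.
For the lax theory, repeat Construction~\ref{con:V} using only the strings in which all $\gamma_a^i$ and $\delta_e$ are zero.
These are preserved by both operations in Construction~\ref{con:Y}.
The categories $\bX$ and $\bT_e$ are then replaced by $X$, and the map $\bT_e\to\bX^e$ by the diagonal.
The proof of Lemma~\ref{lem:Y} is unchanged.
We obtain a lax theory on $\QCoh(X)$ for the pairing $p_\sharp(E\otimes F)$.
This pairing is perfect, as it is the usual self-duality of $\QCoh(X)$ twisted by $\omega_X[\dim X]$.
\end{proof}

\subsection{Descent at a node}

Let $p=(B,I,\{e\},C)$ have a single edge $e=\{a,a'\}$, and let $p\to p'$ be the gluing of $e$.
The graph $\Gamma'$ of $p'$ is a disjoint union of stars.
Choose degrees for its vertices, and call the resulting $A$-graph $H$.
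Let $\Sigma_n$ be the set of strings of length $n$ on $p$ which vanish on the legs and induce these degrees on $\Gamma'$.
Put
\[
\fW_n=\coprod_{\sigma\in\Sigma_n}\fM_{G(\sigma)},\qquad\fW=\fM_H\times_{\Mbar_{\Gamma'}}\Mbar_\Gamma .
\]
Gluing and stabilization give an augmentation $q_n\colon\fW_n\to\fW$ of this simplicial stack.
Each $\Sigma_n$ is finite, and gluing maps between Costello's stacks are finite and unramified \cite[\S2]{Cos}.
So the maps $q_n$ are finite.

\begin{proposition}\label{prop:descent}
Let $q_\bullet\colon W_\bullet\to W$ be the base change of $\fW_\bullet\to\fW$ along any map from a derived algebraic stack $W$.
For every $F\in\QCoh(W)$, the map
\[
F\to\Tot\,q_{n*}q_n^*F
\]
is an equivalence.
\end{proposition}

\begin{proof}
The nondegenerate strings in $\Sigma_\bullet$ have bounded length, since their total degree is fixed.
A degeneracy does not change the graph.
So the totalization is a finite limit, and it commutes with pullbacks and tensor products.
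As the maps $q_n$ are affine, it is enough to treat $W=\fW$ and $F=\cO$.
This case can be checked locally.

Let $\widetilde C$ be a geometric point of $\fM_H$, and let $U$ be the strict henselization of a smooth chart at this point.
The map $\Mbar_\Gamma\to\Mbar_{\Gamma'}$ is finite and unramified.
So $U\times_{\fM_H}\fW$ is a disjoint union of pieces, one for each node $\nu$ of the stabilization of $\widetilde C$ together with a labeling of its branches by $a$ and $a'$ of type $\Gamma$.
Fix one piece $D$.
It is the derived zero locus of the pullback $\tau$ of a smoothing parameter of $\nu$.

The preimage of $\nu$ in $\widetilde C$ is a node or a tree of rational curves.
Let $\nu_1,\dots,\nu_k$ be the nodes met along the path through it from the branch $a$ to the branch $a'$.
Their smoothing parameters $t_1,\dots,t_k$ are part of a coordinate system on $U$.
Put $D_i=\{t_i=0\}$.
The node $\nu$ persists exactly when some $\nu_i$ does.
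At the generic point of $D_i$, stabilization is an isomorphism near $\nu_i$, so $\tau$ vanishes to order one there.
Hence $\tau$ is a unit times $t_1\cdots t_k$, and $D$ is the reduced normal crossings divisor $D_1\cup\dots\cup D_k$.

A point of $\fW_n$ above the closed point of $D$ is a way of cutting $\widetilde C$ at a sequence of nodes $\nu_{j_0},\dots,\nu_{j_{2n+1}}$ with $j_0\le\dots\le j_{2n+1}$.
The string is read off from the degrees of the pieces.
Two consecutive indices are equal exactly when the corresponding entry of the string is zero.
Indeed, the part of $\widetilde C$ between two distinct nodes is a two-pointed curve of genus zero, which cannot be stable if its degree is zero.
The cutting extends over the locus where the chosen nodes persist.
Therefore
\[
\fW_n\times_{\fW}D=\coprod_{j_0\le\dots\le j_{2n+1}}D_{j_0\cdots j_{2n+1}},
\]
where $D_J$ denotes the smooth subscheme defined by the $t_j$ with $j\in J$.

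This simplicial scheme is the edgewise subdivision of $[n]\mapsto\coprod_{j_0\le\dots\le j_n}D_{j_0\cdots j_n}$.
Edgewise subdivision does not change totalizations, since the subdivision of each simplex is contractible.
Passing to normalized complexes, it remains to see that
\[
0\to\cO_D\to\bigoplus_{|J|=1}\cO_{D_J}\to\bigoplus_{|J|=2}\cO_{D_J}\to\cdots
\]
is exact.
By flatness we may replace $U$ by $\operatorname{Spec}\CC[t_1,\dots,t_k]$, where the complex splits as a sum over monomials.
Let $M$ be the set of variables absent from a given monomial.
Its summand is zero if $M$ is empty, and otherwise it is the augmented cochain complex of the simplex with vertex set $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The assertions about $\cQ_X$ are Lemma~\ref{lem:free} and Proposition~\ref{prop:perfect}.
The object underlying $V_{g,n}$ is computed by base change from \eqref{eq:Yn}.
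It is the sum over $\beta$ of $(\ev,\st)_\sharp\cO=((\ev,\st)_*\cO)^\vee$.

It remains to show that $V$ takes every morphism of $\Curv$ to a cocartesian morphism.
Each morphism is a composite of a base change and of gluings of single pairs.
So we need only consider a span $p_0\leftarrow p\to p'$, where $p\to p'$ is as above and $p\to p_0$ cuts $e$.
Write
\[
h\colon\bY(p)\to\bL(p)\to\bL(p'),\qquad h'\colon\bY(p')\to\bL(p').
\]
By Lemma~\ref{lem:Y} and base change, the cocartesian transport of $V(p_0)$ is $h_\sharp\cO$.
We must show that the map $h_\sharp\cO\to h'_\sharp\cO$ induced by $\bY(p)\to\bY(p')$ is an equivalence.

We check this at an object $S\to\bL(p')$, that is, at a map $S\to B\times X^{I'}$.
The map $h$ is a left fibration followed by a projection, so Proposition~\ref{prop:admissible} applies to it.
The fibers of $h$ and $h'$ decompose according to the degrees of the vertices of $\Gamma'$.
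Fix these degrees, and hence $H$.
The corresponding part of the fiber of $h'$ is
\[
W=S\times_{\Mbar_{\Gamma'}\times X^{I'}}Z(H)\simeq S\times_{\Mbar_\Gamma\times X^{I'}}\bigl(Z(H)\times_{\fM_H}\fW\bigr).
\]
The corresponding part of the fiber of $h$ has nerve
\[
W_n=\coprod_{\sigma\in\Sigma_n}S\times_{\Mbar_\Gamma\times X^{I'}}Z(G(\sigma)).
\]
Each $H\to G(\sigma)$ is a disjoint union of active maps.
So Proposition~\ref{prop:segal}(2) gives $W_\bullet\simeq W\times_{\fW}\fW_\bullet$.

By \eqref{eq:bar}, mapping our morphism into an object $F\in\QCoh(S)$ produces
\[
\Map(\cO_W,F|_W)\to\Tot\,\Map(\cO_{W_n},F|_{W_n}).
\]
This is an equivalence by Proposition~\ref{prop:descent}.
\end{proof}

\section{Comparison with quantum \texorpdfstring{$K$}{K}-theory}\label{sec:K}

We finish by identifying the invariants of the theory and computing an example.

\begin{proof}[Proof of Theorem~\ref{thmC}]
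By \eqref{eq:freepairing}, contracting a variable with $\Fr E^\vee$ amounts to restricting it to $X$, tensoring with $E^\vee$, and applying $p_\sharp$.
We know the underlying objects of $\Fr E_2^\vee$ and of $V_{g,n}$ from Lemma~\ref{lem:free} and Theorem~\ref{thmB}.
The two displayed formulas now follow from the projection formula and the identity $f_\sharp(F^\vee)=(f_*F)^\vee$ for perfect $F$.

We turn to the unit.
Let $\bY\to\Mbar_{g,n}\times\bX^n$ be the left fibration of Construction~\ref{con:Y} for the universal stable curve.
By \eqref{eq:freepairing} and base change, the contraction of $V_{g,n+1}$ with $\Fr\cO_X$ is the pushforward of $\cO$ along a left fibration
\[
\bY^+\to\Mbar_{g,n+1}\times\bX^n .
\]
The nerve of $\bY^+$ is obtained from that of $\bY$ by replacing each graph $G=G(\sigma)$ with the graph $G^+$ that has one more leg at the central vertex.

Forgetting the extra point gives a map $\fM_{G^+}\to\fM_G$ and a contraction from $\cC_{G^+}$ to the pullback of $\cC_G$.
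Both are natural in $\sigma$.
Composition with the contraction gives a natural map
\[
Z(G)\times_{\fM_G}\fM_{G^+}\to Z(G^+).
\]
It is an isomorphism on classical truncations, since the only components contracted have degree zero.
It is also an equivalence on tangent complexes relative to $\fM_{G^+}$.
Indeed, these are the cohomology of the pullback of $T_X$ to the curve, and the derived pushforward of $\cO$ along the contraction is $\cO$.
So the map is an equivalence, and we obtain a map of left fibrations
\[
\bY^+\to\Mbar_{g,n+1}\times_{\Mbar_{g,n}}\bY .
\]

The stack $\fM_{g,n+1,\beta}$ is the universal curve over $\fM_{g,n,\beta}$ \cite[\S2]{Cos}.
So on fibers our map is a base change of the stabilization morphism $c$ of that curve.
Since $c_*\cO\simeq\cO$, pullback along any base change of $c$ is fully faithful.
The two pushforwards of $\cO$ therefore corepresent the same functor on each fiber, and they are equivalent.
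\end{proof}

\begin{remark}
The gluing equivalences preserve total degree.
In each degree, the proof of Proposition~\ref{prop:descent} gives a finite resolution of the restriction of the Gromov--Witten kernel to a boundary divisor.
Its $k$-th term comes from curves in which $k$ two-pointed rational curves of nonzero degree have been inserted at the node.
On taking classes in $K$-theory, the resulting alternating sum is the geometric series for the inverse of the Givental--Lee metric.
This is the splitting formula of \cite{Giv,Lee}.
\end{remark}

\begin{example}\label{ex:proj}
Let $X=\mathbb P^r$ with $r\geq1$.
For $d\ge1$ the stack $Z_{0,2,d}$ is smooth and classical, and its evaluation map to $X\times X$ is surjective with unirational general fiber.
So $\ev_*\cO\simeq\cO_{X\times X}$ by \cite[Theorem 3.1]{BM}, and
\[
T(F)\simeq F\oplus\bigoplus_{d\ge1}\cO_X\otimes p_\sharp F .
\]
The objects $\Fr\cO,\Fr\cO(1),\dots,\Fr\cO(r)$ are compact generators of $\cQ_X$.
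Since $R\Gamma(\cO(-j))=0$ for $1\le j\le r$, we find that
\[
R\Hom(\Fr\cO(i),\Fr\cO(j))\simeq\Hom(\cO(i),\cO(j))
\]
unless $i=j=0$.

In the remaining case there is one additional generator in each degree $d\geq1$.
The product of the generators of degrees $d$ and $d'$ is dual to the restriction of constant functions from $Z_{0,2,d+d'}$ to $Z_{0,2,d}\times_XZ_{0,2,d'}$, so it is the generator of degree $d+d'$.
The endomorphism algebra of $\Fr\cO$ is thus a polynomial ring $\CC[Q]$.

It follows that $\cQ_X$ is the derived category of an ordinary algebra.
This algebra is obtained from Beilinson's quiver with relations by adding a loop $Q$ at the vertex $\cO$, subject to the relation that its composite with each arrow out of $\cO$ is zero.
By Theorem~\ref{thmB}, its derived category carries a cohomological field theory in all genera.
\end{example}

\begin{thebibliography}{HHLN23}

\bibitem[Bar17]{Bar} C.~Barwick, \emph{Spectral Mackey functors and equivariant algebraic $K$-theory (I)}, Adv. Math. \textbf{304} (2017).

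\bibitem[BR26]{BR} L.~Basualdo Bonatto and M.~Robertson, \emph{Galois actions on surfaces and a higher genus Grothendieck--Teichm\"uller group}, arXiv:2606.01466.

\bibitem[Beh97]{Beh} K.~Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. \textbf{127} (1997).

\bibitem[BM11]{BM} A.~Buch and L.~Mihalcea, \emph{Quantum $K$-theory of Grassmannians}, Duke Math. J. \textbf{156} (2011).

\bibitem[CJS95]{CJS} R.~Cohen, J.~Jones, and G.~Segal, \emph{Floer's infinite dimensional Morse theory and homotopy theory}, The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[Cos06]{Cos} K.~Costello, \emph{Higher genus Gromov--Witten invariants as genus zero invariants of symmetric products}, Ann. of Math. \textbf{164} (2006).

\bibitem[GHN17]{GHN} D.~Gepner, R.~Haugseng, and T.~Nikolaus, \emph{Lax colimits and free fibrations in $\infty$-categories}, Doc. Math. \textbf{22} (2017).

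\bibitem[GK98]{GK} E.~Getzler and M.~Kapranov, \emph{Modular operads}, Compositio Math. \textbf{110} (1998).

\bibitem[Giv00]{Giv} A.~Givental, \emph{On the WDVV equation in quantum $K$-theory}, Michigan Math. J. \textbf{48} (2000).

\bibitem[HRY20]{HRY} P.~Hackney, M.~Robertson, and D.~Yau, \emph{A graphical category for higher modular operads}, Adv. Math. \textbf{365} (2020), arXiv:1906.01143.

\bibitem[HR17]{HR} J.~Hall and D.~Rydh, \emph{Perfect complexes on algebraic stacks}, Compos. Math. \textbf{153} (2017).

\bibitem[HHLN23]{HHLN} R.~Haugseng, F.~Hebestreit, S.~Linskens, and J.~Nuiten, \emph{Two-variable fibrations, factorisation systems and $\infty$-categories of spans}, Forum Math. Sigma \textbf{11} (2023).

\bibitem[Kha22]{Khan} A.~Khan, \emph{$K$-theory and $G$-theory of derived algebraic stacks}, Jpn. J. Math. \textbf{17} (2022).

\bibitem[KM94]{KM} M.~Kontsevich and Yu.~Manin, \emph{Gromov--Witten classes, quantum cohomology, and enumerative geometry}, Comm. Math. Phys. \textbf{164} (1994).

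\bibitem[Lee04]{Lee} Y.-P.~Lee, \emph{Quantum $K$-theory, I: Foundations}, Duke Math. J. \textbf{121} (2004).

\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[LT18]{LT} J.~Lurie and H.~L.~Tanaka, \emph{Associative algebras and broken lines}, arXiv:1805.09587.

\bibitem[MR18]{MR} E.~Mann and M.~Robalo, \emph{Brane actions, categorifications of Gromov--Witten theory and quantum $K$-theory}, Geom. Topol. \textbf{22} (2018).

\bibitem[MG19]{MG} A.~Mazel-Gee, \emph{On the Grothendieck construction for $\infty$-categories}, J. Pure Appl. Algebra \textbf{223} (2019).

\bibitem[MW23]{MW} L.~M\"uller and L.~Woike, \emph{Cyclic framed little disks algebras, Grothendieck--Verdier duality and handlebody group representations}, Q. J. Math. \textbf{74} (2023).

\bibitem[PY20]{PY} M.~Porta and T.~Y.~Yu, \emph{Non-archimedean quantum $K$-invariants}, arXiv:2001.05515.

\bibitem[STV15]{STV} T.~Sch\"urg, B.~To\"en, and G.~Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. \textbf{702} (2015).

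\bibitem[Sto22]{Stoll} R.~Stoll, \emph{Modular operads as modules over the Brauer properad}, Theory Appl. Categ. \textbf{38} (2022).

\bibitem[To\"e13]{Toen} B.~To\"en, \emph{Operations on derived moduli spaces of branes}, arXiv:1307.0405.

\end{thebibliography}

\end{document}
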